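\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title{Existence and maximum wave speed\\ in the Riemann problem with arbitrary data\\ for systems with a convex entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth system of conservation laws on $\R^n$ with a strictly convex, superlinear entropy has a self-similar entropy solution for all Riemann data. Strict hyperbolicity, genuine nonlinearity and growth conditions on the flux are not assumed. The theorem extends to convex state spaces at whose boundary the entropy blows up. If the entropy is not superlinear, it holds with a possible singular measure in the solution. We also give an explicit bound, in terms of the data only, on the wave speeds of every self-similar entropy solution. As an application, the Riemann problem of ideal magnetohydrodynamics is solved for arbitrary states and a general, possibly non-convex, equation of state. For the co-volume gas its maximum wave speed is bounded in closed form.
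\end{abstract}

\section{Introduction}
We address two questions about the Riemann problem for a system of $n$ conservation laws. Does it have a solution when the two states are far apart, and how fast can that solution travel? Many numerical methods rely on both answers, see e.g.\ Harten, Lax and van Leer \cite{HLL}. In the method of Guermond and Popov \cite{GPinv}, an upper bound on the wave speed defines the artificial viscosity. The invariant domains and the entropy inequalities are then obtained by averaging an exact Riemann solution, whose existence is an assumption. For the Euler equations with the co-volume equation of state, the same authors computed a guaranteed bound in \cite{GPfast}. They also showed that the largest characteristic speed of the two states is not such a bound. Other bounds have been derived since in \cite{TMS,CGP} and, for a class of non-convex equations of state, by Favrie and Maier \cite{FM}. All these results use the wave curves of the system or of a simpler substitute.

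The existence theory has a similar limitation. Nearby states of a strictly hyperbolic system are treated by Lax \cite{Lax}, Liu \cite{Liu}, Tzavaras \cite{Tz} and Bianchini \cite{Bi}. Large data are covered for classes of two equations \cite{Da73,DD,ST}, and for gas dynamics under structural conditions on the equation of state \cite{Liu,Smith,MP}. We refer to \cite[Chap.~9]{Dabook} for a survey. The closest general result that we know is due to Sever \cite{Sever}. It combines an entropy estimate with degree theory, and it assumes strict hyperbolicity and a strong form of genuine nonlinearity, one degenerate field being allowed. These assumptions fail in magnetohydrodynamics (MHD) and in elasticity. The wave patterns of MHD have been studied in detail \cite{Go,To}, but we are not aware of a proof that a solution always exists.

The contribution of this paper is to show that a convex entropy answers both questions, with no information on wave curves. Let $\eta(W|V)$ be the relative entropy and let $\lambda_1\le\dots\le\lambda_n$ be the characteristic speeds. We prove that every self-similar entropy solution with data $(U_L,U_R)$ has its waves in the sector
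\[
\min_{\eta(W|U_L)\le \eta(U_R|U_L)}\lambda_1(W)\ \le\ \frac xt\ \le\
\max_{\eta(W|U_R)\le \eta(U_L|U_R)}\lambda_n(W).
\]
Thus the traditional estimate becomes correct once each of the two states is replaced by the relative entropy ball that reaches the other one. We then prove that a solution exists for all data, as a limit of the self-similar viscous approximations of Dafermos \cite{Da73}. That method has so far been used with uniform $L^\infty$ and $BV$ bounds, which are unknown for general systems. We replace the first bound by a maximum principle for the primitive of the relative entropy, and the second by a lemma of Sard type. We prove neither uniqueness nor bounded variation. For a general system the solution is only shown to be locally integrable with finite entropy. For gas dynamics and MHD it is bounded.

Notation and the notion of solution are introduced in \S\ref{Sec:prelim}. The wave speeds are estimated in \S\ref{Sec:speed}, see Theorem~\ref{Thm:speed}. The main result of the paper is the existence Theorem~\ref{Thm:exist}, proved in \S\ref{Sec:exist}. Gas dynamics and MHD are treated in \S\ref{Sec:MHD}, see Theorem~\ref{Thm:MHD} and Corollary~\ref{Cor:covolume}. The lemma of Sard type is proved in Appendix~\ref{Sec:Sard}.

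\section{Preliminaries}\label{Sec:prelim}
This section fixes the assumptions and the class of solutions.

\subsection{Formulation of the problem}
Let $\Omega\subset\R^n$ be open and convex, and let $f\in C^\infty(\Omega;\R^n)$. Given two distinct states $U_L,U_R\in\Omega$, we consider
\begin{equation}\label{RP}
\partial_tU+\partial_xf(U)=0,\qquad
U(x,0)=\begin{cases}U_L&\text{if $x<0$},\\ U_R&\text{if $x>0$}.\end{cases}
\end{equation}
A convex entropy is a convex function $\eta\in C^2(\Omega)$ for which there is a flux $q$ with $Dq=D\eta\,Df$. We assume that one such pair satisfies
\begin{equation}\label{A}
\eta\in C^\infty(\Omega),\qquad D^2\eta>0,\qquad
\eta(W)\to+\infty\ \text{ as $W$ tends to any point of $\partial\Omega$}.
\end{equation}
The last condition is void if $\Omega=\R^n$. The matrix $D^2\eta\,Df$ is symmetric, so $Df$ has real eigenvalues $\lambda_1\le\dots\le\lambda_n$. The relative entropy and its flux \cite{Da79,DiP} are
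\begin{align*}
\eta(W|V)&:=\eta(W)-\eta(V)-\nabla\eta(V)\cdot(W-V),\\
q(W;V)&:=q(W)-q(V)-\nabla\eta(V)\cdot(f(W)-f(V)).
\end{align*}
We write $\eta_Z:=\eta(\cdot|U_Z)$ and $q_Z:=q(\cdot\,;U_Z)$ for $Z\in\{L,R\}$.

\begin{lemma}\label{Lem:balls}
Let $V\in\Omega$. There is $C$ such that $|W|+|\eta(W)|\le C(1+\eta(W|V))$ on $\Omega$. Each set $\{\eta(\cdot|V)\le M\}$ is a compact subset of $\Omega$, and the ratio $q(\cdot\,;V)/\eta(\cdot|V)$ is bounded on it.
\end{lemma}
\begin{proof}
The convex function $\eta(\cdot|V)$ vanishes at $V$ and is positive on a small sphere around $V$. It therefore grows at least linearly, which gives the first claim. Compactness then follows from \eqref{A}. Near $V$ we have $q(W;V)=O(|W-V|^2)$ and $\eta(W|V)\ge c|W-V|^2$.
\end{proof}

\subsection{Self-similar solutions}
For a function $U$ of $\xi=x/t$ and a state $V\in\Omega$, we set
\[
G:=f(U)-\xi U,\qquad H:=q(U)-\xi\eta(U),\qquad H_V:=q(U;V)-\xi\eta(U|V).
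\]
These quantities are related by
\begin{equation}\label{HV}
H_V=H-\nabla\eta(V)\cdot G-q(V)+\nabla\eta(V)\cdot f(V)+\xi\big(\eta(V)-\nabla\eta(V)\cdot V\big).
\end{equation}

\begin{definition}[Fans]\label{Def:fan}
Let $U:\R\to\Omega$ be locally integrable, equal to $U_L$ near $-\infty$ and to $U_R$ near $+\infty$. We call $U$ a \emph{generalized fan} if $G$ is locally integrable and the following two conditions hold.
\begin{enumerate}
\item[(i)] $G'=-U-m$ in the sense of distributions, where $m$ is a finite $\R^n$-valued measure that is singular with respect to the Lebesgue measure.
\item[(ii)] For all $V\in\Omega$ and all $\xi_1<\xi_2$ outside a null set,
\begin{equation}\label{entropy}
H_V(\xi_1)-H_V(\xi_2)\ge\int_{\xi_1}^{\xi_2}\eta(U|V)\dd\xi .
\end{equation}
\end{enumerate}
We call $U$ a \emph{fan} if in addition $m=0$.
\end{definition}

Fans are the self-similar entropy solutions of \eqref{RP} with finite speed. Indeed, \eqref{entropy} shows that $\eta(U)$ is locally integrable, and then so are $f(U)=G+\xi U$ and $q(U)=H+\xi\eta(U)$. When $m=0$, the two conditions read $G'=-U$ and $H'\le-\eta(U)$. These are the relations $\partial_tU+\partial_xf(U)=0$ and $\partial_t\eta(U)+\partial_xq(U)\le0$ for $U(x/t)$. A nonzero $m$ describes a delta shock, or a vacuum in mass coordinates.

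\section{Estimation of the extreme wave speeds}\label{Sec:speed}
The classical relative entropy argument \cite{Da79,DiP} bounds the speed of propagation by the supremum of $|q_Z|/\eta_Z$ over the range of the solution, which is unknown. We show here that a set determined by the data can be used instead, even if the solution leaves this set.

\begin{theorem}[Wave speeds]\label{Thm:speed}
Let $U$ be a generalized fan with values in a set $\mathcal A\subset\Omega$ (one can always take $\mathcal A=\Omega$). Define
\begin{equation}\label{lambdas}
\begin{aligned}
\lambda_L&:=\inf\Big\{\frac{q_L(W)}{\eta_L(W)}:\ W\in\mathcal A,\ 0<\eta_L(W)\le\eta_L(U_R)\Big\},\\
\lambda_R&:=\sup\Big\{\frac{q_R(W)}{\eta_R(W)}:\ W\in\mathcal A,\ 0<\eta_R(W)\le\eta_R(U_L)\Big\}.
\end{aligned}
\end{equation}
Then $U=U_L$ a.e.\ on $(-\infty,\lambda_L)$ and $U=U_R$ a.e.\ on $(\lambda_R,\infty)$.
\end{theorem}
\begin{proof}
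Both numbers are finite by Lemma~\ref{Lem:balls}. Let $M:=\eta_L(U_R)$ and $N(\xi):=\int_{-\infty}^\xi\eta_L(U)$. Inequality \eqref{entropy} with $V=U_L$ gives
\begin{equation}\label{N}
N(\xi)\le\xi\,\eta_L(U(\xi))-q_L(U(\xi))\qquad\text{for a.e.\ $\xi$}.
\end{equation}
Set $\Delta(\xi):=N(\xi)-M(\xi-\lambda_L)$. At almost every $\xi>\lambda_L$ where $\eta_L(U)\le M$, we infer from \eqref{N} that $N\le(\xi-\lambda_L)\eta_L(U)$, hence $\Delta\le0$. This has two consequences. First, $\Delta\le0$ for large $\xi$, because $U=U_R$ there. Second, $\Delta'=\eta_L(U)-M>0$ almost everywhere on the set $\{\xi>\lambda_L,\ \Delta>0\}$. If $\Delta(\lambda_L)$ were positive, the second fact would keep $\Delta$ positive on $[\lambda_L,\infty)$, contradicting the first. Thus $N(\lambda_L)=0$. The other half follows by changing $(\xi,f,q)$ into $(-\xi,-f,-q)$.
\end{proof}

\begin{corollary}[Characteristic speeds]\label{Cor:eig}
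We have
\[
\lambda_L\ge\min\{\lambda_1(W):\eta_L(W)\le\eta_L(U_R)\},\qquad
\lambda_R\le\max\{\lambda_n(W):\eta_R(W)\le\eta_R(U_L)\}.
\]
\end{corollary}
\begin{proof}
We integrate along a segment in the entropy variables, as in Tadmor \cite{Ta}. Let $V,W\in\Omega$ and $t\in[0,1]$. By Lemma~\ref{Lem:balls}, $(1-t)\eta(\cdot|V)+t\eta(\cdot|W)$ has a unique minimizer $W_t$. It satisfies $\nabla\eta(W_t)=(1-t)\nabla\eta(V)+t\nabla\eta(W)$, so it is smooth in $t$ and $\nabla\eta(W_t)-\nabla\eta(V)=tD^2\eta(W_t)\dot W_t$. Hence
\[
\frac{\mathrm d}{\mathrm dt}\eta(W_t|V)=t\,\dot W_t\cdot D^2\eta\,\dot W_t,\qquad
\frac{\mathrm d}{\mathrm dt}q(W_t;V)=t\,\dot W_t\cdot D^2\eta\,Df\,\dot W_t .
\]
The first identity shows that $\eta(W_t|V)\le\eta(W|V)$. The ratio of the two derivatives lies in $[\lambda_1(W_t),\lambda_n(W_t)]$, and we conclude by integrating in $t$.
\end{proof}

\begin{remark}[Accuracy]
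With $\mathcal A=\Omega$, a Taylor expansion gives $\lambda_L=\lambda_1(U_L)+O(|U_R-U_L|)$ and $\lambda_R=\lambda_n(U_R)+O(|U_R-U_L|)$. For Burgers' equation with $\eta=\frac12U^2$ and $(U_L,U_R)=(1,0)$, the shock speed is $\frac12$ and $[\lambda_L,\lambda_R]=[\frac13,\frac23]$.
\end{remark}

\section{Existence for arbitrary data}\label{Sec:exist}
We now construct a solution. Our goal is the following statement.

\begin{theorem}[Existence]\label{Thm:exist}
Assume \eqref{A}. For all $U_L,U_R\in\Omega$ there is a generalized fan $U$. It is the almost everywhere limit of a sequence of viscous fans \eqref{visc}, and it satisfies \eqref{entropy} for every convex entropy of the system. If moreover
\begin{equation}\label{super}
\eta(W)/|W|\to\infty\qquad\text{as $|W|\to\infty$, $W\in\Omega$},
\end{equation}
then $U$ is a fan, i.e., $U(x/t)$ is a weak entropy solution of \eqref{RP}.
\end{theorem}

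\begin{remark}[Examples]
Both \eqref{A} and \eqref{super} hold, with $\eta=\frac12|U|^2$, for the symmetric system $f=\nabla\Phi$, whatever the potential $\Phi\in C^\infty(\R^n)$. They also hold for plane waves in a hyperelastic solid,
\[
\partial_tw-\partial_xu=0,\qquad \partial_tu-\partial_x\nabla\Sigma(w)=0,
\]
with $\eta=\frac12|u|^2+\Sigma(w)$, if the stored energy $\Sigma$ satisfies \eqref{A} and \eqref{super} on its domain. In both cases the eigenvalues may cross and genuine nonlinearity may fail. Since $G$ is locally bounded, $U$ is bounded whenever $|f(W)|/|W|\to\infty$ at infinity. The system of Keyfitz and Kranzer \cite{KK}, $f(u,v)=(u^2-v,\frac13u^3-u)$, is known to produce delta shocks. Its entropy $\exp(\frac12u^2-v)$ satisfies \eqref{A} but not \eqref{super}.
\end{remark}

\subsection{Viscous fans}
Let $M:=2\max(\eta_L(U_R),\eta_R(U_L))$. Choose $\Lambda>0$ such that $|q_Z|\le\Lambda\eta_Z$ on $\{\eta_Z\le M\}$ for $Z\in\{L,R\}$, and set $\ell:=\Lambda+1$. The scalar function
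\[
\nu:=(1+|\nabla\eta|^2)\operatorname{tr}\big((D^2\eta)^{-1}\big)
\]
is smooth and positive on $\Omega$, and $\nu D^2\eta\ge(1+|\nabla\eta|^2)I$. For $\eps\in(0,1]$ and $\kappa\in[0,1]$ we consider
\begin{equation}\label{visc}
\eps(\nu(U)U')'+\xi U'=\kappa f(U)'\ \text{ on $(-\ell,\ell)$},\qquad U(-\ell)=U_L,\quad U(\ell)=U_R .
\end{equation}
A viscous fan is a solution with $\kappa=1$. This is the regularization of \cite{Da73} up to the factor $\nu$, which serves only to keep $U$ in a compact set for fixed $\eps$. The entropy dissipation is
\begin{equation}\label{mu}
\mu:=\eps\nu(U)\,U'\cdot D^2\eta(U)U'\ \ge\ \eps(1+|\nabla\eta(U)|^2)|U'|^2 .
\end{equation}

\begin{lemma}[A priori estimates]\label{Lem:apriori}
There is $C$, independent of $\eps$ and $\kappa$, such that every smooth solution $U:[-\ell,\ell]\to\Omega$ of \eqref{visc} satisfies, for all $\xi\in[-\ell,\ell]$,
\begin{gather}
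\int_{-\ell}^\xi\eta_L(U)\le M(\xi+\Lambda)_++C\sqrt\eps,\qquad
\int_\xi^{\ell}\eta_R(U)\le M(\Lambda-\xi)_++C\sqrt\eps,\label{ap1}\\
\int_{-\ell}^\ell\mu\le C,\qquad \eta_L(U(\xi))\le C/\sqrt\eps.\label{ap2}
\end{gather}
\end{lemma}
\begin{proof}
Let $N(\xi):=\int_{-\ell}^\xi\eta_L(U)$. We multiply \eqref{visc} by $\nabla\eta(U)-\nabla\eta(U_L)$ and integrate from $-\ell$. Since $\eta_L$, $\nabla\eta_L$ and $q_L$ vanish at $U_L$, we obtain
\begin{equation}\label{Nvisc}
N(\xi)+\int_{-\ell}^\xi\mu=\eps\nu(U)N''+\xi N'-\kappa q_L(U).
\end{equation}

(1) \emph{Maximum principle.} Set $y:=\xi+\Lambda$ and $\psi:=\frac M2\big(y+\sqrt{y^2+\eps}\big)$. Then
\[
0<\psi\le My_++\tfrac M2\sqrt\eps,\qquad 0<\psi'<M,\qquad y\psi'\le\psi,\qquad \psi''\le\tfrac{M}{2\sqrt\eps}.
\]
Consider a maximum point of $N-\psi$ on $[-\ell,\ell]$. It is not $\ell$, because $N'(\ell)=\eta_L(U_R)\le\frac M2<\psi'(\ell)$. If it is $-\ell$, then $N<\psi$ everywhere. Otherwise we have $\eta_L(U)=N'=\psi'<M$ and $N''\le\psi''$ at this point. The state $U$ then lies in the compact set $\{\eta_L\le M\}$, and \eqref{Nvisc} gives
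\[
N\le\eps\nu(U)\psi''+(\xi+\Lambda)\psi'\le C\sqrt\eps+\psi .
\]
This proves the first bound in \eqref{ap1}. The second follows by reflection.

(2) \emph{Dissipation.} By step (1) there is a constant $K$, independent of $U$, $\eps$ and $\kappa$, with $N(1)<\frac14K$. The function $N(\xi)-K(\xi-\frac12)^2$ is negative at $0$ and $1$, and nonnegative at $\frac12$. It therefore has a local maximum at some $\xi_1\in(0,1)$, where $\eta_L(U)=N'\le K$ and $N''\le2K$. Evaluating \eqref{Nvisc} at $\xi_1$ gives $\int_{-\ell}^0\mu\le C$. By reflection, $\int_0^\ell\mu\le C$. Finally, \eqref{mu} implies $|\eta_L(U)'|\le C\sqrt{\mu/\eps}$, and the last bound follows by integration.
\end{proof}

\begin{lemma}\label{Lem:visc}
For every $\eps\in(0,1]$, problem \eqref{visc} with $\kappa=1$ has a smooth solution $U^\eps$ with values in $\Omega$.
\end{lemma}
\begin{proof}
We use the Leray--Schauder degree, as in \cite{Da73}. Take $K$ larger than $\eta_L(U_R)$ and than the bound $C/\sqrt\eps$ in \eqref{ap2}. Let $\mathcal O$ be the set of continuous maps $V:[-\ell,\ell]\to\Omega$ with $\max\eta_L(V)<K$. It is open, bounded and convex in $C([-\ell,\ell];\R^n)$. For $V\in\overline{\mathcal O}$, define $U=T(\kappa,V)$ by
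\[
\eps\nu(V)U'=\kappa f(V)+Y,\qquad Y'=-\xi U',\qquad U(-\ell)=U_L,\quad U(\ell)=U_R .
\]
Eliminating $U'$ gives a linear equation for $Y$ with a scalar coefficient. Its solutions are $Y=gY_0+\kappa Y_1$, where the scalar function $g>0$ and the function $Y_1$ depend on $V$ only. The vector $Y_0\in\R^n$ is determined by $\int U'=U_R-U_L$. Hence $T$ is well defined, continuous and bounded in $C^1$, so it is compact.

Fixed points of $T(\kappa,\cdot)$ are smooth solutions of \eqref{visc}, and by Lemma~\ref{Lem:apriori} none lies on $\partial\mathcal O$. For $\kappa=0$, the function $U$ takes its values in the segment $[U_L,U_R]$, so $T(0,\cdot)$ maps $\overline{\mathcal O}$ into $\mathcal O$. The degree of $I-T(\kappa,\cdot)$ on $\mathcal O$ is therefore $1$ for all $\kappa$.
\end{proof}

\subsection{Passage to the limit}
The estimates above do not control the oscillations of $U^\eps$ directly. They do give compactness for the viscous analogues of $G$ and $H$. The next lemma, proved in Appendix~\ref{Sec:Sard}, allows us to show that $G(\xi)$ and $H(\xi)$ determine the state for almost every $\xi$.

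\begin{lemma}[Sard's theorem along a curve]\label{Lem:Sard}
Let $O\subset\R^d$ be open and let $\Psi\in C^\infty(O;\R^k)$. Let $J\subset\R$ be an open interval and let $\Gamma:J\to\R^k$ be a map whose first component is $\Gamma_1(\xi)=\xi$. There is a null set $\mathcal N\subset J$ with the following property. If $\xi\notin\mathcal N$ and $\Gamma$ is differentiable at $\xi$, then
\[
\Gamma'(\xi)\in\operatorname{range}D\Psi(X)\qquad\text{for every $X\in O$ with $\Psi(X)=\Gamma(\xi)$}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{Thm:exist}]
There are four steps. We work on $J:=(-\ell,\ell)$ and do not relabel subsequences.

(1) \emph{Convergence of the fluxes.} Set
\[
R^\eps:=\eps\nu(U^\eps)(U^\eps)',\quad G^\eps:=f(U^\eps)-\xi U^\eps-R^\eps,\quad
H^\eps:=q(U^\eps)-\xi\eta(U^\eps)-\nabla\eta(U^\eps)\cdot R^\eps,
\]
and define $H_V^\eps$ from $G^\eps$ and $H^\eps$ by \eqref{HV}. Equation \eqref{visc} gives
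\begin{equation}\label{Geps}
(G^\eps)'=-U^\eps,\qquad (H^\eps)'=-\eta(U^\eps)-\mu^\eps,\qquad (H^\eps_V)'=-\eta(U^\eps|V)-\mu^\eps .
\end{equation}
These derivatives are bounded in $L^1(J)$ by Lemmas~\ref{Lem:balls} and~\ref{Lem:apriori}. Moreover, for every $K>0$,
\begin{equation}\label{tight}
\big|\{\eta_L(U^\eps)>K\}\big|\le C/K,\qquad \int_{\{\eta_L(U^\eps)\le K\}}|R^\eps|^2\le C_K\,\eps ,
\end{equation}
where the second bound follows from \eqref{mu}. Thus $R^\eps\to0$ in measure. Also, for each $\eps$ there is a point at which $G^\eps$ and $H^\eps$ are bounded independently of $\eps$, so both are uniformly bounded. By Helly's theorem we may assume that $G^\eps\to G$ and $H^\eps\to H$ pointwise, where $G$ and $H$ have bounded variation. We may also assume that $R^\eps\to0$ almost everywhere.

For every $V$, the function $H_V$ defined by \eqref{HV} is nonincreasing, being the limit of $H_V^\eps$. At each $\xi$ where $G$ and $H$ are differentiable we therefore have
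\begin{equation}\label{phi}
\phi_\xi(V):=H'(\xi)+\eta(V)-\nabla\eta(V)\cdot\big(G'(\xi)+V\big)\le0\qquad\text{for all $V\in\Omega$}.
\end{equation}

(2) \emph{The fluxes determine the state.} We apply Lemma~\ref{Lem:Sard} with
\[
\Psi(\xi,W):=\big(\xi,\ f(W)-\xi W,\ q(W)-\xi\eta(W)\big),\qquad \Gamma(\xi):=\big(\xi,G(\xi),H(\xi)\big).
\]
The curve $\Gamma$ is differentiable almost everywhere. Let $\xi\notin\mathcal N$ be a point of differentiability, and let $W\in\Omega$ be any solution of
\begin{equation}\label{fiber}
f(W)-\xi W=G(\xi),\qquad q(W)-\xi\eta(W)=H(\xi).
\end{equation}
By the lemma there is $Y\in\R^n$ such that
\[
G'(\xi)=(Df(W)-\xi I)Y-W,\qquad H'(\xi)=\nabla\eta(W)\cdot(Df(W)-\xi I)Y-\eta(W).
\]
Hence $\phi_\xi(W)=0$. In view of \eqref{phi}, $W$ is a maximum point of $\phi_\xi$, so
\[
0=\nabla\phi_\xi(W)=-D^2\eta(W)\big(G'(\xi)+W\big).
\]
We conclude that, for almost every $\xi$, the only possible solution of \eqref{fiber} is $U(\xi):=-G'(\xi)$.

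(3) \emph{Convergence of the states.} By Fatou's lemma, $\liminf\eta_L(U^\eps(\xi))<\infty$ for almost every $\xi$. The sequence $U^\eps(\xi)$ then has a cluster point in $\Omega$. Since $R^\eps(\xi)\to0$, every such point solves \eqref{fiber} and thus equals $U(\xi)$. In particular $U(\xi)\in\Omega$ and $U(\xi)$ solves \eqref{fiber}. For all $K,\delta>0$, the indicator function of $\{\eta_L(U^\eps)\le K,\ |U^\eps-U|>\delta\}$ tends to zero almost everywhere. Together with \eqref{tight}, this shows that $U^\eps\to U$ in measure, and we may assume that the convergence holds almost everywhere. By \eqref{ap1}, $U=U_L$ on $(-\ell,-\Lambda)$ and $U=U_R$ on $(\Lambda,\ell)$. We extend $U$ to $\R$ by these constants.

(4) \emph{The limit is a solution.} The absolutely continuous part of the distributional derivative of $G$ is $-U$. This is item (i) of Definition~\ref{Def:fan}. By \eqref{Geps},
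\begin{equation}\label{weak}
U^\eps\rightharpoonup U+m\qquad\text{in the sense of measures on $J$}.
\end{equation}
Because $\nu$ is a scalar, the last identity in \eqref{Geps} holds for every convex entropy, with a nonnegative dissipation in place of $\mu^\eps$. We integrate it between two points at which $U^\eps\to U$ and $R^\eps\to0$, and Fatou's lemma gives \eqref{entropy}. Finally, if \eqref{super} holds, then \eqref{ap1} implies that $U^\eps$ is equi-integrable. In that case $U^\eps\to U$ in $L^1(J)$ and $m=0$.
\end{proof}

\subsection{Two consequences}
We first show that the solution is constant wherever it is not sonic. Limits in $\xi$ are taken in the set of full measure on which $U^\eps\to U$ and \eqref{fiber} holds.

\begin{proposition}[Structure of the fan]
Assume \eqref{A} and \eqref{super}, and let $U$ be the fan constructed above. Let $V\in\Omega$ be a cluster value of $U(\xi)$ as $\xi\downarrow\xi_0\in J$. If $V$ is an isolated solution of the Rankine--Hugoniot relation $f(W)-\xi_0W=G(\xi_0)$, then $U(\xi)\to V$ as $\xi\downarrow\xi_0$. If $\xi_0$ is not an eigenvalue of $Df(V)$, then $U=V$ on some interval $(\xi_0,\xi_0+\delta)$. The same statements hold to the left of $\xi_0$.
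\end{proposition}
\begin{proof}
Suppose that $V$ is isolated and that $U(\xi)\not\to V$. For some small $r$, the annulus $r\le|W-V|\le2r$ contains no solution, and $U$ passes infinitely often from one side of it to the other as $\xi\downarrow\xi_0$. Since $U^\eps\to U$ in $L^1(J)$, the functions $G^\eps$ converge uniformly to the continuous function $G$. Hence $|R^\eps|\ge c>0$ whenever $U^\eps(\xi)$ is in the annulus, $\xi$ is close to $\xi_0$ and $\eps$ is small. There $\mu^\eps\ge c'|(U^\eps)'|$, so each crossing contributes at least $c'r$ to $\int\mu^\eps$. The number of crossings tends to infinity as $\eps\to0$, which contradicts \eqref{ap2}.

If $Df(V)-\xi_0I$ is invertible, then $V$ is isolated. By the implicit function theorem, $U$ is a smooth function of $(\xi,G(\xi))$ just to the right of $\xi_0$. It is therefore absolutely continuous there, and $(Df(U)-\xi I)U'=0$ gives $U'=0$.
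\end{proof}

The second consequence is the property on which the schemes of \cite{HLL,GPinv} rest. It does not require \eqref{super}.

\begin{corollary}[Averaged state]
Assume \eqref{A}. Let $\lambda^-\le\lambda_L$ and $\lambda^+\ge\lambda_R$ with $\lambda^-<\lambda^+$, where $\mathcal A=\Omega$ in \eqref{lambdas}. Then
\[
\overline U:=\frac{\lambda^+U_R-\lambda^-U_L-f(U_R)+f(U_L)}{\lambda^+-\lambda^-}
\]
belongs to $\Omega$, and every convex entropy pair $(\tilde\eta,\tilde q)$ satisfies
\begin{equation}\label{bar}
\tilde\eta(\overline U)\le\frac{\lambda^+\tilde\eta(U_R)-\lambda^-\tilde\eta(U_L)-\tilde q(U_R)+\tilde q(U_L)}{\lambda^+-\lambda^-}.
\end{equation}
\end{corollary}
\begin{proof}
Take $U$ from Theorem~\ref{Thm:exist}, and let $\xi_1\uparrow\lambda^-$ and $\xi_2\downarrow\lambda^+$ in \eqref{entropy}. By Theorem~\ref{Thm:speed} and \eqref{HV}, the right-hand side of \eqref{bar} is at least $\tilde\eta(V)+\nabla\tilde\eta(V)\cdot(\overline U-V)$ for all $V\in\Omega$. Suppose that $\overline U\notin\Omega$. For $\tilde\eta=\eta$, this expression would tend to $+\infty$ as $V$ approaches $\partial\Omega$ along the segment from $U_L$ to $\overline U$. Thus $\overline U\in\Omega$, and we take $V=\overline U$.
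\end{proof}

\section{Gas dynamics and magnetohydrodynamics}\label{Sec:MHD}
The entropy of a gas is not superlinear and does not blow up at vacuum. In this section we apply Theorem~\ref{Thm:exist} in mass coordinates, and we show that the measure $m$ can only represent a vacuum region.

\subsection{Statement of the result}
Let $\rho$ be the density, $u$ the normal velocity, and $v,B\in\R^2$ the transverse velocity and magnetic field. The normal field $B_n\in\R$ is a constant. With $P:=p+\frac12|B|^2$ and $\mathcal E:=\rho e+\frac12\rho(u^2+|v|^2)+\frac12|B|^2$, the equations are
\begin{equation}\label{MHD}
\partial_tc+\partial_xg=0,\qquad
c=\begin{pmatrix}\rho\\B\\\rho u\\\rho v\\\mathcal E\end{pmatrix},\qquad
g=\begin{pmatrix}\rho u\\uB-B_nv\\\rho u^2+P\\\rho uv-B_nB\\u(\mathcal E+P)-B_nB\cdot v\end{pmatrix}.
\end{equation}
The internal energy is a smooth function $e(\tau,s)$ of the specific volume $\tau=1/\rho>b\ge0$ and of the specific entropy $s>s_*\ge-\infty$. We assume that
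\begin{equation}\label{EOS}
D^2e>0,\quad e>0,\quad p:=-\partial_\tau e>0,\quad\theta:=\partial_se>0,\quad \lim_{\tau\downarrow b}e(\tau,s)=\infty .
\end{equation}
No condition is placed on $\partial_\tau^2p$ or on the sign of $\partial_sp$.

A \emph{bounded fan} of \eqref{MHD} is a bounded measurable function $(\rho,u,v,B,p,e)$ of $\zeta=x/t$ that equals the data for large $|\zeta|$ and satisfies \eqref{MHD} and $\partial_t(\rho s)+\partial_x(\rho us)\ge0$ in the sense of distributions. The equation of state holds where $\rho>0$, and $p=\rho s=0$ where $\rho=0$.

For $Z\in\{L,R\}$ we introduce the following functions of the state:
\begin{align*}
D_Z&:=\tfrac12(u-u_Z)^2+\tfrac12|v-v_Z|^2+\tfrac12\tau|B-B_Z|^2+e-e_Z+p_Z(\tau-\tau_Z)-\theta_Z(s-s_Z),\\
Q_Z&:=(P-P_Z)(u-u_Z)-B_n(B-B_Z)\cdot(v-v_Z).
\end{align*}
Let $M_Z$ be the value of $D_Z$ at the other initial state, let $s_{\min}:=\min(s_L,s_R)$, and set
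\begin{equation}\label{SZ}
S_Z:=\sup\big\{|Q_Z|/D_Z:\ s\ge s_{\min},\ 0<D_Z\le M_Z\big\}.
\end{equation}

\begin{theorem}[MHD]\label{Thm:MHD}
Assume \eqref{EOS}, and consider any $B_n$ and any two distinct states with $\tau>b$ and $s>s_*$.
\begin{enumerate}
\item[(i)] The Riemann problem for \eqref{MHD} has a bounded fan. If $B_n=0$ and $B_L=B_R=0$, this fan has $B\equiv0$ and solves the Euler equations.
\item[(ii)] The numbers $S_L$ and $S_R$ are finite. Every bounded fan satisfies $s\ge s_{\min}$ where $\rho>0$. It equals the left state for $\zeta<u_L-\tau_LS_L$ and the right state for $\zeta>u_R+\tau_RS_R$.
\end{enumerate}
\end{theorem}

\subsection{Mass coordinates}
Set $\beta:=\tau B$ and $E:=\tau\mathcal E=e+\frac12(u^2+|v|^2)+\frac{|\beta|^2}{2\tau}$. The Lagrangian form of \eqref{MHD} is \eqref{RP} with
\begin{equation}\label{Lag}
U=(\tau,\beta,u,v,E),\qquad f(U)=(-u,\,-B_nv,\,P,\,-B_nB,\,Pu-B_nB\cdot v).
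\end{equation}
From $\theta\dd s=\mathrm dE-u\dd u-v\cdot\mathrm dv+P\dd\tau-B\cdot\mathrm d\beta$ we obtain $Ds\,Df=0$. Thus every function of $s$ is an entropy with zero flux. As a function of $(\tau,\beta,u,v,s)$, the energy $E$ has a positive definite Hessian and $\partial_sE>0$. It follows that $-s$ has a positive definite Hessian as a function of $U$. A direct computation shows that its relative entropy and relative flux at $U_Z$ are $D_Z/\theta_Z$ and $Q_Z/\theta_Z$.

Fix $s_0\in(s_*,s_{\min})$ and set
\begin{equation}\label{etaMHD}
\Omega:=\{s>s_0\}=\Big\{\tau>b,\ E>e(\tau,s_0)+\tfrac12(u^2+|v|^2)+\tfrac{|\beta|^2}{2\tau}\Big\},\qquad\eta:=-\log(s-s_0).
\end{equation}
The set $\Omega$ is open and convex. The last condition in \eqref{EOS} implies that $s=s_0$ on $\partial\Omega$, so \eqref{A} holds. It also implies that $\{s\ge s_{\min}\}$ is closed in $\R^7$. As in Lemma~\ref{Lem:balls}, the set $\{s\ge s_{\min},\ D_Z\le M_Z\}$ is then compact and $S_Z$ is finite.

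The passage between the two forms is a self-similar version of Wagner's transformation \cite{Wa}. Write $G=f(U)-\xi U=(G_\tau,G_\beta,G_u,G_v,G_E)$. If $\rho>0$ and $\zeta=u+\xi\tau$, then
\begin{equation}\label{link}
G_\tau=-\zeta,\qquad c=\rho\,(1,\beta,u,v,E),\qquad g-\zeta c=(-\xi,G_\beta,G_u,G_v,G_E).
\end{equation}
For functions of $\zeta$, with $\xi:=\rho(\zeta-u)$, the system \eqref{MHD} and its entropy inequality read
\begin{equation}\label{Euler}
\frac{\mathrm d}{\mathrm d\zeta}(g-\zeta c)=-c,\qquad\frac{\mathrm d}{\mathrm d\zeta}(\xi s)\le\rho s .
\end{equation}

\subsection{Proof of Theorem~\ref{Thm:MHD}}
\begin{proof}[Proof of (i)]
Let $U^\eps$, $U$ and $m$ be given by Theorem~\ref{Thm:exist} for \eqref{Lag} and \eqref{etaMHD}. The system is invariant under $(\xi,u,v)\mapsto(-\xi,-u,-v)$, so the first two steps are written for $\xi>0$ only.

(1) \emph{The measure $m$ is supported at $\xi=0$.} Fix $\delta\in(0,\frac12)$. Constants in this step may depend on $\delta$ but not on $\eps$. Since $U^\eps$ is bounded in $L^1$, there is $\xi_\eps\in(\delta,2\delta)$ with $|U^\eps(\xi_\eps)|\le C$. On $[\xi_\eps,\ell]$ we use the variable $\sigma$ defined by $\mathrm d\xi=\eps\nu(U^\eps)\dd\sigma$, and a dot denotes $\mathrm d/\mathrm d\sigma$. Then $\dot U^\eps=f(U^\eps)-\xi U^\eps-G^\eps$, and $G^\eps$ is bounded. Dropping the index $\eps$, we have
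\begin{gather*}
\dot\tau=-\xi\tau-u+O(1),\qquad \dot u=-\xi u+P+O(1),\\
\dot v=-\xi v-B_nB+O(1),\quad \dot\beta=-\xi\beta-B_nv+O(1),\quad \dot E=-\xi E+Pu-B_nB\cdot v+O(1),
\end{gather*}
with $\delta\le\xi\le\ell$. Since $P>0$, the second equation gives $u\ge-C$. The first then gives $\tau\le C$.

Suppose that $u(\sigma_0)=K$ with $K$ large. The second equation shows that $u\ge K\exp(-\ell)-C$ for $\sigma_0\le\sigma\le\sigma_0+1$, as long as $\xi\le\ell$. The endpoint $\xi=\ell$, where $u=u_R$, is therefore not reached in this interval. The first equation now gives $\tau(\sigma_0+1)\le C-K\exp(-\ell)$, and $\tau>0$ forces $K\le C$. Thus $u$ is bounded.

By the second equation, the integral of $P$ over any $\sigma$-interval of length at most one is bounded. Since $|B|\le1+P$ and $\xi\ge\delta$, Duhamel's formula bounds $v$, then $\beta$, then $E$. Hence $U^\eps$ is uniformly bounded on $[2\delta,\ell]$, and the claim follows from \eqref{weak}.

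(2) \emph{Bounds up to $\xi=0$.} On $(0,\infty)$, the function $G$ is absolutely continuous and $G'=-U$. Inequality \eqref{entropy} for the entropy $-s$ reduces to $(\xi s)'\le s$. So $s$ is nonincreasing and $s\ge s_R$. By concavity $s\le C(1+|U|)$, so $s$ is integrable near $0$, and $\xi s\to0$ as $\xi\downarrow0$.

Let $\zeta:=-G_\tau=u+\xi\tau$, so that $\zeta'=\tau$. We have $P=G_u+\xi u\le G_u+\xi\zeta$, so $p$ and $B$ are bounded on $(0,\ell)$. If $B_n\ne0$, we set $\omega:=-G_\beta/B_n$, so that $\omega'=\beta/B_n$. If $B_n=0$, the equations $(\xi v)'=v$ and $(\xi\beta)'=\beta$ give $v=v_R$ and $\beta=\beta_R$, and we set $\omega:=v_R$. In both cases $v=\omega-\xi\omega'$. Define
\[
\Phi:=G_E-\zeta G_u-\omega\cdot G_v-\tfrac12\xi(\zeta^2+|\omega|^2).
\]
Substituting $G=f(U)-\xi U$ gives $\Phi=-\xi h$, where
\[
h:=e+\tfrac12\tau|B|^2+P\tau-B_nB\cdot\omega'+\tfrac12\xi^2(\tau^2+|\omega'|^2).
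\]
On the other hand, $G'=-U$, $G_u+\xi\zeta=P+\xi^2\tau$ and $G_v+\xi\omega=-B_nB+\xi^2\omega'$. Differentiating $\Phi$, we find $\Phi'=-h-\xi^2(\tau^2+|\omega'|^2)$. Hence $h'=\xi(\tau^2+|\omega'|^2)\ge0$, and $h$ is bounded above on $(0,\ell)$. Since $B_nB\cdot\omega'$ equals $\tau|B|^2$ or $0$, we have
\[
h\ge e+\tfrac12(u-\zeta)^2+\tfrac12|v-\omega|^2 .
\]
Thus $e$, $u$ and $v$ are bounded. So is $\rho$, because $e(\tau,s_0)\le e$.

(3) \emph{The atom at $\xi=0$.} Let $(m_\tau,m_\beta,m_u,m_v,m_E):=G(0-)-G(0+)$ be the mass of $m$. We have $m_\tau\ge0$ by \eqref{weak}. Since $E^\eps$ is bounded in $L^1$, the velocities are bounded in $L^2$, so $m_u=m_v=0$. For every $X\in\R^2$ the function $E^\eps-X\cdot\beta^\eps+\frac12|X|^2\tau^\eps$ is nonnegative. Therefore
\begin{equation}\label{cone}
m_E-X\cdot m_\beta+\tfrac12|X|^2m_\tau\ge0\qquad\text{for all $X\in\R^2$}.
\end{equation}
Since $U$ is integrable near $0$, there are sequences $\xi_j\to0\pm$ along which $\xi_jU(\xi_j)\to0$ and $(u,v,B,P)$ has a limit $(u_\pm,v_\pm,B_\pm,P_\pm)$. Passing to the limit in $G=f(U)-\xi U$ gives $P_+=P_-$, $B_nB_+=B_nB_-$ and
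\[
m_\tau=u_+-u_-,\qquad m_\beta=B_n(v_+-v_-),\qquad m_E=B_-\cdot m_\beta-P_-m_\tau .
\]
At $X=B_-$, the left-hand side of \eqref{cone} equals $m_\tau(\frac12|B_-|^2-P_-)$, which is nonpositive. It therefore vanishes, and so does its gradient in $X$. We conclude that
\begin{equation}\label{atom}
m_\tau\big(P_--\tfrac12|B_-|^2\big)=0,\qquad m_\beta=m_\tau B_-,\qquad m_E=\tfrac12m_\tau|B_-|^2 .
\end{equation}

(4) \emph{Return to Eulerian coordinates.} The map $\xi\mapsto\zeta$ is increasing and locally absolutely continuous on each half-line, with a Lipschitz inverse. It sends $(-\infty,0)$ onto $(-\infty,u_-)$ and $(0,\infty)$ onto $(u_+,\infty)$. We use it to define the solution on these two intervals. There \eqref{Euler} follows from \eqref{link} and $\mathrm d\xi=\rho\dd\zeta$.

If $m_\tau=0$, then $m=0$ by \eqref{atom}, and $g-\zeta c$ is continuous at $\zeta=u_-=u_+$. If $m_\tau>0$, we fill the interval $(u_-,u_+)$ with the vacuum state
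\[
\rho=p=e=0,\qquad(u,v,B)=(u_-,v_-,B_-).
\]
In this interval $g-\zeta c$ is affine with slope $-c=-(0,B_-,0,0,\frac12|B_-|^2)$. It is continuous at $u_-$ because $P_-=\frac12|B_-|^2$, and at $u_+$ by the last two relations in \eqref{atom}. In both cases $\xi s$ tends to $0$ at $u_\pm$. Hence \eqref{Euler} holds on $\R$. If $B_n=0$ and $B_L=B_R=0$, then $B\equiv0$ by step (2).
\end{proof}

\begin{proof}[Proof of (ii)]
Consider any bounded fan. By \eqref{Euler}, $\xi=\rho(\zeta-u)$ is a Lipschitz function of $\zeta$ with derivative $\rho$. In particular $\rho=0$ almost everywhere on $\{\xi=0\}$. On $\{\xi\ne0\}$ the density is locally bounded below, because $u$ is bounded. Thus $\zeta\mapsto\xi$ is locally bi-Lipschitz there, and $U$ is a function of $\xi$. The entropy inequality becomes $\xi s'\le0$, which gives $s\ge s_{\min}$.

For some constant $k$ we have $D_L=E-u_Lu-v_L\cdot v+P_L\tau-B_L\cdot\beta-\theta_Ls+k$. Up to an additive constant, $\xi D_L-Q_L$ is therefore equal to
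\[
-G_E+u_LG_u+v_L\cdot G_v+P_L\zeta+B_L\cdot G_\beta-\theta_L\xi s+k\xi .
\]
If the $G$'s are read as the components of $g-\zeta c$, this expression makes sense in vacuum too. By \eqref{Euler}, its derivative in $\zeta$ is at least
\[
\mathcal E-\rho u_Lu-\rho v_L\cdot v+P_L-B_L\cdot B-\theta_L\rho s+k\rho .
\]
This quantity equals $\rho D_L$ where $\rho>0$, and $p_L+\frac12|B-B_L|^2>0$ where $\rho=0$. Integrating, we obtain $\int_{-\infty}^\xi D_L\le\xi D_L-Q_L$ for almost every $\xi$. This is \eqref{N}, the only consequence of the equations used in the proof of Theorem~\ref{Thm:speed}. Hence $U=U_L$ for $\xi<-S_L$, that is, for $\zeta<u_L-\tau_LS_L$. The right side is symmetric.
\end{proof}

\subsection{The co-volume gas}
We finish with a non-iterative bound on $S_Z$ for the equation of state of \cite{GPfast}. Here $e=\exp(s)(\tau-b)^{1-\gamma}$ with $\gamma>1$, so that $p=(\gamma-1)e/(\tau-b)$ and $\theta=e$. The product of $\rho$ and the fast magnetosonic speed is the number $C_f(\tau,e,|B|)>0$ given by
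\[
2C_f^2=A+\sqrt{A^2-4C_0^2B_n^2/\tau},\qquad
C_0^2:=\frac{\gamma(\gamma-1)e}{(\tau-b)^2},\qquad A:=C_0^2+\frac{|B|^2+B_n^2}{\tau}.
\]

\begin{corollary}[Closed-form estimate]\label{Cor:covolume}
Let $K:=\min_Ze_Z(\tau_Z-b)^{\gamma-1}$ and
\[
\hat e_Z:=\big(\sqrt{e_Z}+\sqrt{M_Z}\big)^2,\qquad
\hat\tau_Z:=b+(K/\hat e_Z)^{\frac1{\gamma-1}},\qquad
\hat B_Z:=|B_Z|+\sqrt{M_Z/(2\hat\tau_Z)}.
\]
Then all the waves of every bounded fan of \eqref{MHD} lie in the sector
\[
u_L-\tau_L\,C_f(\hat\tau_L,\hat e_L,\hat B_L)\le\frac xt\le u_R+\tau_R\,C_f(\hat\tau_R,\hat e_R,\hat B_R).
\]
\end{corollary}
\begin{proof}
Consider a state admitted in \eqref{SZ}. We drop the index $Z$ from the quantities with a hat. Set $w:=e/e_Z$, $y:=(\tau-b)/(\tau_Z-b)$ and $r:=w/y=p/p_Z$. The thermodynamic part of $D_Z$ is
\[
T:=e_Z(w-1-\log w)+(\gamma-1)e_Z(y-1-\log y).
\]
Since $w-1-\log w\ge(\sqrt w-1)^2$, we have $e\le\hat e$. Then $s\ge s_{\min}$ gives $\tau\ge\hat\tau$, and $\frac12\tau|B-B_Z|^2\le M_Z$ gives $\frac12|B+B_Z|\le\hat B$.

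Next, $\log(wy^{\gamma-1})=\gamma\log(yr^{1/\gamma})\le\gamma(yr^{1/\gamma}-1)$. Hence $T\ge e_Z\,y\,\chi(r)$ with $\chi(r):=r+\gamma-1-\gamma r^{1/\gamma}$. This function has its minimum $0$ at $r=1$, and $|\chi'(r)|\ge\frac{\gamma-1}{\gamma}|r-1|/\max(1,r)$. It follows that
\[
T\ge\frac{(\tau-b)(p-p_Z)^2}{2\gamma\max(p,p_Z)}\ge\frac{(p-p_Z)^2}{2\hat C_0^2},\qquad\hat C_0:=C_0(\hat\tau,\hat e).
\]
Let $X_1:=\sqrt{2T}$ and $X_2:=\sqrt\tau\,|B-B_Z|$. We have shown that, componentwise,
\[
\begin{pmatrix}|P-P_Z|\\|B_n||B-B_Z|\end{pmatrix}\le
\begin{pmatrix}\hat C_0&\hat B/\sqrt{\hat\tau}\\0&|B_n|/\sqrt{\hat\tau}\end{pmatrix}
\begin{pmatrix}X_1\\X_2\end{pmatrix}.
\]
The operator norm of this matrix is $\hat C_f:=C_f(\hat\tau,\hat e,\hat B)$. Therefore
\[
|Q_Z|\le\hat C_f\big(X_1^2+X_2^2\big)^{\frac12}\big((u-u_Z)^2+|v-v_Z|^2\big)^{\frac12}\le\hat C_fD_Z .
\]
Thus $S_Z\le\hat C_f$, and Theorem~\ref{Thm:MHD}(ii) applies.
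\end{proof}

\begin{remark}[Weak and strong jumps]
As the jump tends to zero, the two bounds in Corollary~\ref{Cor:covolume} converge to the extreme characteristic speeds. For strong jumps they remain valid but are pessimistic, since they grow faster than linearly in $|u_L-u_R|$. When there is no magnetic field and $\gamma\le\frac53$, the algorithm of \cite{GPfast} is more accurate.
\end{remark}

\appendix
\section{Sard's theorem along a curve}\label{Sec:Sard}
We prove Lemma~\ref{Lem:Sard} here. The case $k=1$ is the Morse--Sard theorem for smooth functions \cite{Sard}, and the induction below is modelled on its usual proof. Note that no smoothness of $\Gamma$ is available.

\begin{proof}[Proof of Lemma~\ref{Lem:Sard}]
Let $\mathcal Z$ be the set of points $X\in O$ such that, with $\xi:=\Psi_1(X)$, we have $\xi\in J$, $\Psi(X)=\Gamma(\xi)$, the derivative $\Gamma'(\xi)$ exists, and $\Gamma'(\xi)\notin\operatorname{range}D\Psi(X)$. We must show that $\mathcal N:=\Psi_1(\mathcal Z)$ is a null set. We use induction on $d$, the case $d=0$ being trivial.

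Let $X\in\mathcal Z$ and let $r$ be the rank of $D\Psi(X)$. All the minors of order $r+1$ of $D\Psi$ vanish at $X$. We call $X$ \emph{flat} if they all vanish to infinite order at $X$, or if there is no such minor.

(1) \emph{Points that are not flat.} At such a point, some derivative $F$ of some minor, possibly of order zero, satisfies $F=0$ and $\nabla F\ne0$. The sets $\{F=0,\ \nabla F\ne0\}$ form a countable family of smooth hypersurfaces. Each is covered by countably many charts of dimension $d-1$. Composing $\Psi$ with a chart can only shrink the range of its differential. By the induction hypothesis, the image under $\Psi_1$ of the points that are not flat is a null set.

(2) \emph{An estimate at flat points.} Let $X\in\mathcal Z$ be flat. We take $r$ components of $\Psi$ with independent differentials as coordinates $y\in\R^r$, and we complete them to local coordinates $(y,z)$ near $X$. Up to the order of the components, $\Psi=(y,\psi(y,z))$. The entries of $\partial_z\psi$ are, up to sign, minors of order $r+1$ in the new coordinates. By the Cauchy--Binet formula they are combinations of the old minors with smooth coefficients. So they vanish to infinite order at $X$.

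Let $\tilde X=(\tilde y,\tilde z)\in\mathcal Z$ tend to $X=(y,z)$, and set $\tilde\xi:=\Psi_1(\tilde X)$. Then $\tilde\xi\to\xi$ and $|\tilde y-y|\le|\Gamma(\tilde\xi)-\Gamma(\xi)|=O(|\tilde\xi-\xi|)$. Hence
\begin{align*}
\Gamma(\tilde\xi)-\Gamma(\xi)&=\Psi(\tilde y,z)-\Psi(y,z)+O(|\tilde X-X|^{d+1})\\
&=\partial_y\Psi(X)(\tilde y-y)+O(|\tilde\xi-\xi|^2)+O(|\tilde X-X|^{d+1}).
\end{align*}
We apply a linear form that vanishes on the range of $D\Psi(X)$ and equals $1$ on $\Gamma'(\xi)$. The left-hand side becomes $(\tilde\xi-\xi)(1+o(1))$, and therefore
\begin{equation}\label{flat}
|\Psi_1(\tilde X)-\Psi_1(X)|=O(|\tilde X-X|^{d+1})\qquad\text{as $\tilde X\to X$ in $\mathcal Z$}.
\end{equation}

(3) \emph{Covering.} For an integer $j\ge1$, let $\mathcal Z_j$ be the set of points $X\in\mathcal Z$ with $|X|\le j$ such that
\[
|\Psi_1(\tilde X)-\Psi_1(X)|\le j|\tilde X-X|^{d+1}\qquad\text{for all $\tilde X\in\mathcal Z$ with $|\tilde X-X|\le1/j$}.
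\]
By \eqref{flat}, every flat point belongs to some $\mathcal Z_j$. For $\delta\le1/j$, we can split $\mathcal Z_j$ into $O(\delta^{-d})$ sets of diameter at most $\delta$. The image of each under $\Psi_1$ has diameter at most $j\delta^{d+1}$. Thus $\Psi_1(\mathcal Z_j)$ has outer measure $O(\delta)$ for all small $\delta$, and it is a null set.
\end{proof}

\end{document}
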